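\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\dbl}{\mathsf d}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}

\title[Limit measures on hyperbolic circles]{The limit measures of lattice points on hyperbolic circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

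\begin{abstract}
We determine all limiting angular distributions of the points of the orbit
$\mathrm{PSL}_2(\Z)i$ on expanding hyperbolic circles. They are exactly the
images, under angle doubling, of the limiting distributions of
$\Z^2$-lattice points on Euclidean circles. In particular, every Euclidean
limit occurs in the hyperbolic plane, and the two sets of limits have the
same fractal structure. This was previously within reach only under
conjectures of twin prime type. The main step is to show that, up to
prescribed factors, $n-2$ and $n+2$ can both be products of a fixed number
of primes whose Gaussian factors lie in an arbitrarily narrow sector. For
this we give a short proof, based on the matrix Chernoff inequality, of an
expansion estimate for a divisibility graph.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
We describe every way in which the points of a modular orbit can be
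distributed on large hyperbolic circles. Let $\Gamma=\mathrm{PSL}_2(\Z)$ act
on the upper half plane. For
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$
one has
\[
\|\gamma\|^2:=a^2+b^2+c^2+d^2=2\cosh\operatorname{dist}(\gamma(i),i),
\]
so $\Gamma^n:=\{\gamma\in\Gamma:\|\gamma\|^2=n\}$ parametrizes the orbit
points on one circle about $i$. Put $\Nc=\{n>2:\Gamma^n\ne\emptyset\}$. For
$n\in\Nc$ the directions of these points, as seen from $i$, are recorded by
the probability measure
\[
\mu_n=\frac1{|\Gamma^n|}\sum_{\gamma\in\Gamma^n}\delta_{\theta(\gamma)},
\qquad \theta(\gamma)=\arg\frac{\gamma(i)-i}{1-i\gamma(i)},
\]
on $S^1=\R/2\pi\Z$. On the Euclidean side, let $\Sc$ be the set of positive
integers that are sums of two squares. For $m\in\Sc$ let $\nu_m$ be the
uniform probability measure on the arguments of the Gaussian integers of
norm $m$. Following Kurlberg and Wigman \cite{KW}, we call the weak-$*$
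partial limits of $\{\nu_m\}$ \emph{attainable}.

The measures $\mu_n$ were introduced by Chatzakos, Kurlberg, Lester and
Wigman \cite{CKLW}, who proved that they equidistribute along a density one
subsequence of $\Nc$; see \cite{CF} for other Heegner points. They also
found exceptional behavior. For each attainable $\nu$, some convolution
$\nu\star\tilde\nu$ is a partial limit of $\{\mu_n\}$, where $\tilde\nu$ is
an unspecified measure supported on boundedly many points. Moreover, some
partial limits are not invariant under rotation by $\frac\pi2$.

Since $\tilde\nu$ is not under control, this does not decide whether any
given singular measure occurs. The difficulty is that $\mu_n$ depends on the
angle of \emph{every} split prime dividing $(n-2)(n+2)$, while a sieve leaves
a few prime factors unaccounted for. It is remarked in \cite[\S1.3]{CKLW}
that the hyperbolic analogue of the fractal structure of the attainable
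measures would follow from conjectures related to twin primes in
progressions. We obtain the complete classification unconditionally.

\subsection{Statement of the principal results}

\subsubsection{Classification of the limit measures}
Let $\dbl:S^1\to S^1$ be the doubling map $\theta\mapsto2\theta$.

\begin{thm}\label{thm:class}
A probability measure $\mu$ on $S^1$ is a weak-$*$ partial limit of
$\{\mu_n\}_{n\in\Nc}$ if and only if $\mu=\dbl_*\nu$ for some attainable
measure $\nu$. Further:
\begin{enumerate}
\item[(i)] All these limits occur along odd $n$.
\item[(ii)] The limits along even $n$ are exactly the attainable measures.
These are also exactly the partial limits of $\{\mu_n\}_{n\in\Nc}$ that are
invariant under rotation by $\frac\pi2$.
\item[(iii)] In \textup{(i)} and \textup{(ii)} one may require
$|\Gamma^n|\to\infty$. Every neighborhood of a partial limit contains
$\mu_n$ for $\gg y/(\log y)^5$ integers $n\le y$, when $y$ is large.
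\end{enumerate}
\end{thm}

For example, $\frac12(\delta_0+\delta_\pi)$ is a limit. Thus there are
hyperbolic circles carrying arbitrarily many lattice points, all of them in
two antipodal arcs of arbitrarily small angle. The uniform measure on the
fourth roots of unity, found in the Euclidean setting by Cilleruelo
\cite{Ci}, is also a limit. So is the uniform measure on
$[-\theta,\theta]\cup[\pi-\theta,\pi+\theta]$, for each $0<\theta\le\frac\pi2$.
Lemma~\ref{lem:semigroup} gives explicit generators for the whole set.

\subsubsection{Prime factors in narrow sectors}
For a prime $p\equiv1\md4$ write $p=a^2+b^2$ with $a,b>0$ and $b$ even, and
put $\theta_p=\arctan(b/a)$. By Hecke's theorem these angles are
equidistributed in $(0,\frac\pi2)$. Theorem~\ref{thm:class} rests on the
following result, in which the number of prime factors does not depend on
the width of the sector.

\begin{thm}\label{thm:narrow}
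Let $u,v\ge1$ and $k\ne0$ be pairwise coprime integers with
$u-v\equiv k\md4$, and let $\varepsilon>0$. For large $y$, the equation
\[
un_1-vn_2=k
\]
has $\gg y/(\log y)^5$ solutions with $n_1\le y$, such that each of $n_1,n_2$
is a product of exactly $503$ distinct primes $p\nmid uv$, all satisfying
$p\equiv1\md4$ and $\theta_p<\varepsilon$. The implied constant depends on
$u,v,k,\varepsilon$.
\end{thm}

We have not tried to optimize the numbers $503$ and $5$.

\subsection{Comparison with the Euclidean case}
Kurlberg and Wigman \cite{KW} studied the planar set of pairs
$(\widehat\nu(4),\widehat\nu(8))$ with $\nu$ attainable, and discovered that
it has a fractal structure; see also Sartori \cite{Sa}. By
Theorem~\ref{thm:class}, the pairs $(\widehat\mu(2),\widehat\mu(4))$, with
$\mu$ a hyperbolic limit, form the very same set. The theorem also accounts
for all of the symmetry breaking found in \cite{CKLW}: doubling turns the
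fourfold symmetry of the Euclidean measures into a twofold symmetry, and
nothing else changes.

\subsection{Discussion on two-point correlations}
Theorem~\ref{thm:narrow} is a lower bound for the correlation of two
multiplicatively defined sets. Tao \cite{Ta} attacked such correlations by
dilating by primes, and Helfgott--Radziwi\l\l\ \cite{HR} and Pilatte
\cite{Pi} made this quantitative through the expansion of divisibility
graphs. These methods save at most a small power of the logarithm, which is
too little for sets as sparse as ours.

In 2026, preprints of OpenAI \cite{O1,O2} proved the two-point Chowla
conjecture and introduced weighted dilation graphs. This was followed by
work on divisor correlations and on multiplicative functions at shifted
primes \cite{Wa,LWW,JLL,HLWW,TC}. The closest statement to our
Proposition~\ref{prop:ms} is the mean square estimate of Jiang, Lau and L\"u
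\cite[Theorem 4.1]{JLL}. It requires one coefficient sequence to be the
M\"obius function, so it does not let us restrict all the prime factors on
both sides of the equation.

Three ideas are borrowed from this recent work, as presented in \cite{JLL}.
They are the reduction to a mean square, the padding of the equation by many
shared auxiliary primes, and the comparison of divisibility conditions with
independent random ones through a high moment. We put the padding primes in
the sequence being averaged, so that the graph lives on the integers. We
then replace the combinatorial analysis of the high moment by two
applications of the matrix Chernoff inequality \cite{Tr}, in the spirit of
the sampling estimates of Rudelson and Vershynin \cite{RV}. The resulting
proof is short, and uses no theorem from the preprints just cited. The major
arcs are treated by the method of Matom\"aki and Radziwi\l\l\ \cite{MR}.

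\section{Limit measures: proof of Theorem \ref{thm:class}}

\subsection{A convolution semigroup}
Let $\upsilon_q$ be the uniform measure on the $q$-th roots of unity. For an
integer $a\ge1$ and $\theta\in\R$ put
\[
\sigma_{a,\theta}=\frac1{a+1}\sum_{j=0}^a\delta_{(a-2j)\theta}.
\]
Let $\Gc$ be the set of finite convolutions of such measures. For $q=2,4$
let $\Ac_q$ be the weak-$*$ closure of $\upsilon_q\star\Gc$.

For $m\in\Sc$ let $\tau_m\in\Gc$ be the convolution of the
$\sigma_{a,\theta_p}$ over $p^a\,\|\,m$ with $p\equiv1\md4$. For odd
$m\in\Sc$ let $\nu_m'$ be the uniform measure on the arguments of the
Gaussian integers of norm $m$ with even real part. Unique factorization
gives
\begin{equation}\label{eq:factor}
\nu_m=\upsilon_4\star\delta_{b\pi/4}\star\tau_m\quad(2^b\,\|\,m),
\qquad\qquad
\nu'_m=\upsilon_2\star\delta_{\pi/2}\star\tau_m.
\end{equation}
By \cite[Proposition 1.2]{CKLW}, an integer $n>2$ lies in $\Nc$ if and only
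if $n^2-4\in\Sc$. In that case the angles $\theta(\gamma)$,
$\gamma\in\Gamma^n$, are the arguments of the Gaussian integers of norm
$n^2-4$ with even real part. Each angle arises from exactly two elements
$\gamma$, so
\begin{equation}\label{eq:mun}
\mu_n=\nu'_{n^2-4}\quad(n\text{ odd}),\qquad\qquad
\mu_n=\nu_{n^2-4}\quad(n\text{ even}).
\end{equation}
The Euclidean half of the next lemma is in \cite{KW}.

\begin{lem}\label{lem:semigroup}
The closure of $\{\nu_m\}$ is $\Ac_4$, and this is the set of attainable
measures. The closure of $\{\nu_m'\}$ is $\Ac_2$, and $\Ac_2=\dbl_*\Ac_4$.
The elements of $\Ac_2$ invariant under rotation by $\frac\pi2$ are exactly
those of $\Ac_4$.
\end{lem}

\begin{proof}
We have
\[
\upsilon_4\star\delta_{\pi/4}=\upsilon_4\star\sigma_{1,\pi/4},\qquad
\upsilon_2\star\delta_{\pi/2}=\upsilon_2\star\sigma_{1,\pi/2},\qquad
\upsilon_4=\upsilon_2\star\sigma_{1,\pi/4}\star\sigma_{1,\pi/4}.
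\]
Hence $\nu_m\in\Ac_4\subseteq\Ac_2$ and $\nu'_m\in\Ac_2$, and rotation by
$\frac\pi2$ permutes $\upsilon_2\star\Gc$. The measure
$\upsilon_2\star\sigma_{a,\theta}$ is continuous, even and $\pi$-periodic in
$\theta$. Any finite list of angles in $[0,\frac\pi2]$ can be approximated by
the $\theta_p$ of distinct primes, so \eqref{eq:factor} gives both claims
about closures. Each $\nu_m$ is attainable, as $\nu_{4m}=\nu_m$.

The map $\dbl_*$ is continuous, respects convolution, and sends $\upsilon_4$
to $\upsilon_2$ and $\sigma_{a,\theta}$ to $\sigma_{a,2\theta}$. By
compactness, $\dbl_*\Ac_4=\Ac_2$. Finally, if $\mu\in\Ac_2$ is invariant
under rotation by $\frac\pi2$, then $\mu=\upsilon_4\star\mu\in\Ac_4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

\begin{proof}
By \eqref{eq:mun} and Lemma~\ref{lem:semigroup}, all partial limits lie in
$\Ac_2=\dbl_*\Ac_4$, and those along even $n$ lie in $\Ac_4$.

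Conversely, let $m\in\Sc$ be odd. Apply Theorem~\ref{thm:narrow} with
$(u,v,k)=(m,1,4)$, and put $n=mn_1-2$. Then $n$ is odd and $n^2-4=mn_1n_2$.
Thus $n\in\Nc$ and $\mu_n=\nu'_m\star\tau_{n_1n_2}$.

Next let $m\in\Sc$ be arbitrary. Apply the theorem with
$(u,v,k)=(1,4m,1)$, and put $n=4n_1-2$. Then $n$ is even,
$n^2-4=64mn_1n_2$, and $\mu_n=\nu_m\star\tau_{n_1n_2}$.

In both cases $\tau_{n_1n_2}$ is supported in
$[-1006\varepsilon,1006\varepsilon]$. So every neighborhood of $\nu_m'$
(resp.\ $\nu_m$) contains $\mu_n$ for $\gg y/(\log y)^5$ odd (resp.\ even)
$n\le y$. We may also first multiply $m$ by $s$ new primes with
$\theta_p<\varepsilon/s$. This moves each point by at most $\varepsilon$ and
ensures $|\Gamma^n|\ge2^s$. Lemma~\ref{lem:semigroup} now gives all the
assertions.
\end{proof}

\section{Narrow sectors: proof of Theorem \ref{thm:narrow}}

\subsection{Auxiliary notation}
We may assume $\varepsilon<1$. Implied constants may depend on
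$u,v,k,\varepsilon$, and $x$ is large. We write $e(t)=e^{2\pi it}$ and
$L=\log x$, and set
\[
K=500,\qquad Z=L^{1/8},\qquad Y=\exp(L^{1/5}),\qquad z=\exp(L^{1/4}),
\]
\[
N=x^{1/10},\qquad M=x^{9/10},\qquad X=xYZ^K,\qquad C_0=2^{K+4}uv.
\]
Call a prime $p\equiv1\md4$ \emph{narrow} if $\theta_p<\varepsilon$. Let
$\Zc$ and $\Pc$ be the sets of narrow primes in $(Z,2Z]$ and $(Y,2Y]$
respectively. Let $\Mc$ be the set of products of $K$ distinct primes from
$\Zc$. By Hecke's theorem,
\begin{equation}\label{eq:sizes}
|\Zc|\asymp\frac Z{\log Z},\qquad |\Pc|\asymp\frac Y{\log Y},\qquad
|\Mc|\asymp\Big(\frac Z{\log Z}\Big)^K.
\end{equation}

Fix a smooth, even, $\pi$-periodic function $w\ge0$ of mean $1$ that vanishes
on $[\varepsilon,\pi-\varepsilon]$. Put $\varpi(p)=w(\theta_p)\log p$ for
primes $p\equiv1\md4$, and $\varpi(n)=0$ for all other $n$. We compare
$\varpi$ with a sieve model. Let $V=\prod_{p\le z}(1-1/p)$. Put
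$\varpi^\sharp(n)=V^{-1}$ if $n\equiv1\md4$ and $n$ has no prime factor
$\le z$, and $\varpi^\sharp(n)=0$ otherwise.

\begin{lem}\label{lem:pnt}
Fix $A>0$. Let $I\subseteq[U,2U]$ be an interval, with $x^{1/20}\le U\le x$,
and let $r\le L^A$ be a multiple of $4$. Put $\eta=1$ if $(a,r)=1$ and
$a\equiv1\md4$, and $\eta=0$ otherwise. Then, uniformly for $|t|\le x^2$,
\begin{align}
\sum_{\substack{n\in I\\ n\equiv a\md r}}\varpi(n)n^{-it}
&=\frac\eta{\varphi(r)}\int_Iy^{-it}\,dy+O_A(UL^{-A}),\label{eq:pnt}\\
\sum_{\substack{n\in I\\ n\equiv a\md r}}\varpi^\sharp(n)
&=\frac{\eta|I|}{\varphi(r)}+O_A(UL^{-A}).\label{eq:fl}
\end{align}
\end{lem}

\begin{proof}
The estimate \eqref{eq:fl} follows from the fundamental lemma of the sieve
\cite[Lemma 6.8]{FI}, with level $U^{1/2}$.

For \eqref{eq:pnt}, expand $w$ in a Fourier series, truncated at $|j|\le L$,
and detect the congruence by Dirichlet characters $\chi\md r$. This leads to
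sums over prime ideals of $\Z[i]$ of the Hecke characters
$\lambda^j\cdot(\chi\circ\mathrm{Norm})$, where
$\lambda((\alpha))=(\alpha/|\alpha|)^2$ for $\alpha\equiv1\md2$. Such a
character is principal only if $j=0$ and $\chi$ has conductor $1$ or $4$.
These two cases give the main term.

By Coleman's theorem \cite{Co}, the $L$-function of a Hecke character of
$\Z[i]$ with modulus $\mathfrak f$ and frequency $2j$ has no zeros in
\[
\Re s\ge1-\frac{c}{\max\{\log\mathrm{Norm}(\mathfrak f),\
(\log\mathfrak t)^{2/3}(\log\log\mathfrak t)^{1/3}\}},
\qquad \mathfrak t=|\Im s|+|j|+20,
\]
apart from a possible real zero when the character is real. Together with
Siegel's theorem, this shows that our $L$-functions do not vanish for
$\Re s\ge1-L^{-3/4}$ and $|\Im s|\le x^3$. The explicit formula for the
$L$-function shifted by $it$, truncated at height $\exp(L^{1/5})$, then has
error $O(U\exp(-L^{1/6}))$ for each character.
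\end{proof}

For $g\in\{u,v\}$ and a sequence $\alpha$ define
\[
c_g[\alpha](n)=\sum_{\substack{n=gmpq_1q_2\\ m\in\Mc,\ p\in\Pc,\ N<q_1\le2N}}
\varpi(q_1)\alpha(q_2).
\]
Here $\alpha$ will always be $\varpi$, $\varpi^\sharp$ or
$\varpi-\varpi^\sharp$, restricted to an interval $I\subseteq[M/C_0,C_0M]$.
Then $n$ determines $m$ and $p$, and leaves $O(1)$ choices for $q_1$. Hence
$c_g[\alpha]$ is $O(L^2)$, and it is supported on $n\asymp X$.

\begin{prop}\label{prop:ms}
Let $c=c_g[(\varpi-\varpi^\sharp)1_I]$, with $g$ and $I$ as above. For every
fixed integer $k\ne0$,
\[
\sum_{h}\Big|\sum_{p\in\Pc}c(ph+k)\Big|^2\ll XYL^{-7}.
\]
\end{prop}

We first show that Proposition~\ref{prop:ms} implies the theorem.

\subsection{Proof of Theorem \ref{thm:narrow}}

\begin{proof}
Let $I_1=[M,2M]$ and $I_2=[M/C_0,C_0M]$, and put
\[
\Sigma(\alpha_1,\alpha_2)=\sum_nc_u[\alpha_11_{I_1}](n)\,c_v[\alpha_21_{I_2}](n-k).
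\]
Each sequence $c_g[\alpha](n)$ has the form $\sum_{n=ph,\,p\in\Pc}F(h)$,
where $F\ll L^2$ is supported on $0<h\ll X/Y$. By the Cauchy--Schwarz
inequality and Proposition~\ref{prop:ms}, used with the shifts $k$ and $-k$,
both $\Sigma(\varpi-\varpi^\sharp,\varpi)$ and
$\Sigma(\varpi^\sharp,\varpi-\varpi^\sharp)$ are
$\ll L^2(X/Y)^{1/2}(XYL^{-7})^{1/2}$. Therefore
\begin{equation}\label{eq:compare}
\Sigma(\varpi,\varpi)=\Sigma(\varpi^\sharp,\varpi^\sharp)+O(XL^{-3/2}).
\end{equation}

To bound $\Sigma(\varpi^\sharp,\varpi^\sharp)$ from below, fix the factors
$d=umpq_1$ and $d'=vm'p'q_1'$, and suppose that they are coprime. The
solutions of $dq-d'q'=k$ are $(q,q')=(q_0+d's,\,q_0'+ds)$ with $s\in\Z$. If
$q\in I_1$, then $q'\in I_2$ by the choice of $C_0$.

Since $d-d'\equiv k\md4$ and one of $d,d'$ is odd, there is a class of $s$
modulo $4$ for which $q\equiv q'\equiv1\md4$. Since $d,d',k$ are pairwise
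coprime, an odd prime $\ell$ divides $qq'$ for at most two classes of $s$
modulo $\ell$. As $M/d'\ge x^{1/2}$, the fundamental lemma gives
\[
\sum_{\substack{dq-d'q'=k\\ q\in I_1}}\varpi^\sharp(q)\varpi^\sharp(q')
\gg V^{-2}\,\frac M{d'}\prod_{2<\ell\le z}\Big(1-\frac2\ell\Big)\gg\frac M{Z^KYN}.
\]
The coprime pairs $(d,d')$ carry a proportion $1-o(1)$ of the total weight.
By \eqref{eq:sizes} and \eqref{eq:pnt}, this total is
$\asymp(|\Mc||\Pc|N)^2$, and so
\[
\Sigma(\varpi^\sharp,\varpi^\sharp)\gg\frac X{(\log Z)^{2K}(\log Y)^2}\gg XL^{-1/2}.
\]

By \eqref{eq:compare} the same bound holds for $\Sigma(\varpi,\varpi)$. Each
$n$ contributes $O(L^4)$ to this sum. If the contribution is nonzero, then
$n=un_1$ and $n-k=vn_2$, where $n_1,n_2\ll X$ are products of $K+3=503$
distinct narrow primes exceeding $Z$. This gives $\gg XL^{-9/2}$ solutions.
The theorem follows, since $X$ depends continuously on $x$ and $\log X\sim L$.
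\end{proof}

\section{The mean square estimate: proof of Proposition \ref{prop:ms}}

\subsection{Major and minor arcs}
Put
\[
Q=|k|(2Z)^K=L^{O(1)},\qquad Y_1=\lfloor Y/Q^3\rfloor.
\]
Let $\Fc\subset\R/\Z$ be the set of fractions with denominator at most $Q$,
so that $|\Fc|\le Q^2$. For $t\in\Z$ define
\[
\phi(t)=\frac{1_{1\le t\le Y_1}}{Y_1}\sum_{\xi\in\Fc}e(\xi t),
\qquad\qquad \kappa(t)=1_{t=0}-\phi(t).
\]
Convolution with $\phi$ picks out the major arcs, and convolution with
$\kappa$ the minor arcs. Given a sequence $c$ and disjoint sets
$\Pc_1,\Pc_2\subseteq\Pc$, let
\begin{equation}\label{eq:ci}
c_i(H)=\sum_{p\in\Pc_i,\ p\mid H}c(H/p+k)\qquad(H\in\Z,\ i=1,2).
\end{equation}
Call an integer \emph{free} if no prime of $\Zc$ divides it. The minor arc
estimate holds for arbitrary coefficients.

\begin{prop}\label{prop:minor}
Let $|c'|\le1$, with $c'$ supported on free positive integers $\ll X/Z^K$.
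Let $c(n)=\sum_{n=ma,\,m\in\Mc}c'(a)$. Then
\[
S:=\sum_{H,H'}\kappa(H-H')\,c_1(H)\overline{c_2(H')}\ll XYL^{1-K/40}.
\]
\end{prop}

We prove this in Section~\ref{sec:minor}. On the major arcs we use the
special shape of $c$.

\begin{lem}\label{lem:major}
Let $c$ be as in Proposition~\ref{prop:ms}. For every $A>0$,
\[
\sum_{H,H'}\phi(H-H')\,c_1(H)\overline{c_2(H')}\ll_A XYL^{-A}.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:ms}]
Expand the square. The terms with equal primes contribute $O(XL^5)$. For the
others, note that
\[
\sum_Hc_1(H)\overline{c_2(H)}
=\sum_{p\in\Pc_1}\sum_{p'\in\Pc_2}\sum_hc(p'h+k)\overline{c(ph+k)}.
\]
So the terms with distinct primes sum to four times the average of this
expression over all partitions $\Pc=\Pc_1\sqcup\Pc_2$. Now write
$1_{t=0}=\kappa(t)+\phi(t)$. After division by $O(L^2)$, the sequence $c$
satisfies the hypotheses of Proposition~\ref{prop:minor}. The contribution of
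$\kappa$ is therefore $\ll XYL^{5-K/40}\le XYL^{-7}$, and that of $\phi$ is
bounded by Lemma~\ref{lem:major}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:major}}

\begin{proof}
Since $A$ is arbitrary, we may lose any fixed power of $L$, and in particular
any fixed power of $Q$. The sequences $c_i$ are $O(L^3)$ and supported on
$H\asymp XY$. By Cauchy--Schwarz, it suffices to show that for every $A$ and
each $\xi\in\Fc$,
\begin{equation}\label{eq:short}
\int_\R\Big|\sum_{y<H\le y+Y_1}c_1(H)e(\xi H)\Big|^2dy\ll XY^3L^{-A}.
\end{equation}

Choose $r\le4Q$ with $4\mid r$ and $r\xi\in\Z$. Restrict the prime $p$ in
\eqref{eq:ci} to a residue class modulo $r$, and do the same for each of the
three factors $gmp$, $q_1$, $q_2$ in the definition of $c$. There are $r^4$
choices, and for each of them $e(\xi H)$ is constant and can be dropped. With
these restrictions understood, put
\[
P(t)=\frac1Y\sum_{p\in\Pc_1}p^{-it},\qquad
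G_k(t)=\frac1X\sum_nc(n)(n-k)^{-it}.
\]
For any sequence $b_H$ supported on $H\asymp XY$ one has the Parseval bound
\[
\int_\R\Big|\sum_{y<H\le y+Y_1}b_H\Big|^2dy
\ll XY\int_\R\Big|\sum_Hb_HH^{-it}\Big|^2
\min\Big(\frac{Y_1}{XY},\frac1{|t|}\Big)^2dt.
\]
(As in the proof of \cite[Lemma 14]{MR}, one averages over a common endpoint
to pass to intervals $(y,y(1+\vartheta)]$ with $\vartheta\ll Y_1/(XY)$, and
applies Plancherel's theorem.) Thus \eqref{eq:short} will follow from
\begin{equation}\label{eq:dirichlet}
\int_\R|P(t)G_k(t)|^2\min(1,X^2/t^2)\,dt\ll L^{-A}.
\end{equation}

Let $B=A+4$. The mean value theorem for Dirichlet polynomials
\cite[Theorem 9.1]{IK} gives $\int_{-U}^U|G_k|^2\ll(1+U/X)L^4$. Also
$|P|\le1$. So the range $|t|>XL^B$ contributes $O(L^{-A})$ to
\eqref{eq:dirichlet}, as does the set where $|P(t)|\le L^{-B}$. It remains to
treat
\[
\Tc=\{t:\ |t|\le XL^B,\ |P(t)|>L^{-B}\}.
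\]
Let $s=\lceil2L/\log Y\rceil$. The polynomial $(YP)^s$ has length at most
$(2Y)^s$. Its coefficients lie in $[0,s!]$ and have sum at most $Y^s$. The
mean value theorem gives $\int_{-x^2}^{x^2}|P|^{2s}\ll2^ss!$, whence
\[
|\Tc|\ll2^ss!\,L^{2Bs}=x^{o(1)}.
\]

We next remove the shift. For $t\in\Tc$ and $n\asymp X$, the first two
derivatives of $(1-k/n)^{-it}$ with respect to $\log n$ are $O(L^{2B})$.
Inserting a smooth cutoff and using Fourier inversion in $\log n$, we get
\[
|G_k(t)|\ll L^{2B}\int_\R|G_0(t+\tau)|\frac{d\tau}{1+\tau^2}.
\]
The range $|\tau|>X$ is negligible. It is therefore enough to show, for every
$A'>0$, that
\begin{equation}\label{eq:last}
\int_{\Tc'}|G_0(t)|^2dt\ll L^{3-2A'}
\end{equation}
whenever $\Tc'\subseteq[-2XL^B,2XL^B]$ has measure at most $x^{1/10}$.

We have $G_0\ll|F_1F_2|$, where
\[
F_1(t)=\frac1N\sum_{N<q_1\le2N}\varpi(q_1)q_1^{-it},\qquad
F_2(t)=\frac1M\sum_{q_2\in I}(\varpi-\varpi^\sharp)(q_2)q_2^{-it},
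\]
both sums being over a residue class modulo $r$. For $|t|\le L^{A'}$,
Lemma~\ref{lem:pnt} and partial summation give $F_1\ll1$ and
$F_2\ll L^{-2A'}$, so this range is acceptable. For the other $t\in\Tc'$ we
have $F_1(t)\ll L^{-A'}$ by \eqref{eq:pnt}. Finally, apply the
Hal\'asz--Montgomery inequality \cite[Theorem 9.6]{IK} to the well-spaced
sets $\Tc'\cap(\Z+\tau)$, and integrate over $0\le\tau<1$. This gives
\[
\int_{\Tc'}|F_2|^2\ll\big(M+|\Tc'|(XL^B)^{1/2}\big)L\cdot\frac{L^2}M\ll L^3,
\]
and \eqref{eq:last} follows.
\end{proof}

\section{Expansion: proof of Proposition \ref{prop:minor}}\label{sec:minor}

\subsection{Outline of the proof}
The sum $S$ is a bilinear form on a graph of small degree. Multiplying the
equation by a product $D$ of many primes from $\Zc$ does not change $S$, but
it lets each vertex belong to many edges, since a product $Dm$ can be split
in many ways. The resulting matrix is cut out of a larger matrix $T$ by
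conditions of the form $p\mid a$. We bound $\|T\|$ by Fourier analysis. If
the conditions $p\mid a$ are replaced by random congruences, the matrix
Chernoff inequality bounds the submatrix. A high moment, which involves few
primes at a time, transfers this bound to the true congruences.

\subsection{Preliminaries}
Let $J=\lfloor L^{1/20}\rfloor$, let $\Dc$ be the set of products of $J$
distinct primes from $\Zc$, and let $\Vc=\{Dm:D\in\Dc,\ m\in\Mc\}$. We say
that $D\in\Dc$ \emph{fits} $\Pi\in\Vc$ if $\Pi/D\in\Mc$. At most
$\Delta:=\binom{J+K}K\ll J^K$ values of $D$ fit a given $\Pi$. Since
$J^2=o(|\Zc|)$, counting multisets gives
\begin{equation}\label{eq:V}
\frac{|\Vc|}{|\Dc|}\le\frac{(|\Zc|+J+K)^{J+K}}{(J+K)!}\cdot
\frac{J!}{(|\Zc|-J)^J}\ll\Big(\frac ZJ\Big)^K.
\end{equation}
Put $W=\prod_{\ell\in\Zc}\ell^3$. Then $W\le Y$, so $D\le Y^{1/3}$ for
$D\in\Dc$ and $\Pi\le Y^{2/3}$ for $\Pi\in\Vc$.

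A \emph{state} is a triple $\sigma=(\Pi,a,p)$, where $\Pi\in\Vc$, $a\in\Z$,
and $p$ is any \emph{integer} in $(Y,2Y]$. Define
\[
T(\sigma,\sigma')=\sum_{D\text{ fits }\Pi\text{ and }\Pi'}
\kappa\Big(\frac{\Pi a-\Pi'a'}D-k(p-p')\Big).
\]
Let $f_i(\Pi,a,p)=c'(a/p)$ if $p\in\Pc_i$ and $p\mid a$, and let $f_i$ vanish
on all other states. For every $D\in\Dc$,
\[
c_i(H)=\sum_{\substack{m\in\Mc,\ a,\ p\\ ma-kp=H}}f_i(Dm,a,p).
\]
Summing over $D$, and using \eqref{eq:V}, we obtain
\begin{equation}\label{eq:padded}
|\Dc|\,S=\sum_{\sigma,\sigma'}T(\sigma,\sigma')f_1(\sigma)\overline{f_2(\sigma')},
\qquad
\|f_i\|_2^2\ll|\Vc|\frac{XY}{Z^K}\ll\frac{|\Dc|XY}{J^K}.
\end{equation}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_\T$ for the distance
to the nearest integer. We will use Schur's test: the squared norm of a
matrix is at most its largest absolute row sum times its largest absolute
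column sum.

\subsection{The norm of the full matrix}

\begin{lem}\label{lem:kernel}
Let $\widehat\kappa(\theta)=\sum_t\kappa(t)e(-\theta t)$. Then
$|\widehat\kappa|\le3$, and for integers $1\le q\le Q$,
\[
|\widehat\kappa(\theta)|\min\big(Y,\,Q/\|q\theta\|_\T\big)\ll QY_1.
\]
\end{lem}

\begin{proof}
We have
$\widehat\kappa(\theta)=1-\sum_{\xi\in\Fc}Y_1^{-1}\sum_{t=1}^{Y_1}e((\xi-\theta)t)$.
At most one $\xi$ satisfies $\|\xi-\theta\|_\T<1/(2Q^2)$, and the others
contribute at most $Q^4/Y_1$ in total. This proves the first claim.

The second claim is then clear if $\|q\theta\|_\T\ge1/(2Q^2)$. Otherwise some
$\xi\in\Fc$ satisfies $\|\xi-\theta\|_\T\le\|q\theta\|_\T<1/(2Q^2)$. Then
$\widehat\kappa(\theta)\ll Y_1\|q\theta\|_\T+Q^4/Y_1$, which suffices.
\end{proof}

\begin{lem}\label{lem:full}
We have $\|T\|\ll\Delta^{1/2}Y$.
\end{lem}

\begin{proof}
For $G=(G_D)_{D\in\Dc}\in\ell^2(\Dc\times\Z)$ define a function on states by
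\[
(CG)(\Pi,a,p)=\sum_{Dm=\Pi}G_D(ma-kp)\qquad(D\in\Dc,\ m\in\Mc).
\]
Then $T=C\Kc C^*$, where $\Kc$ convolves each component with $\kappa$. Each
row of $C$ has sum at most $\Delta$. Since $(k,m)=1$, each column has sum at
most $\sum_{m\in\Mc}(Y/m+1)\le2Y$. So $\|C\|^2\le2\Delta Y$, and it remains to
prove $\|C\Kc\|^2\ll Y$.

Let $F$ be finitely supported and $G=\Kc F$. Then
\begin{equation}\label{eq:expand}
\|CG\|_2^2=\sum_{Dm=\tilde D\tilde m}\ \sum_{a,p}
G_D(ma-kp)\overline{G_{\tilde D}(\tilde ma-kp)}.
\end{equation}
The terms with $m=\tilde m$ contribute at most
$2Y\|G\|_2^2\ll Y\|F\|_2^2$. For $m\ne\tilde m$, Parseval's identity in the
variable $a$ shows that the inner sum equals
\[
\int_0^1\frac1{m\tilde m}
\sum_{\substack{\theta,\tilde\theta\in\R/\Z\\ m\theta=\tilde m\tilde\theta=\beta}}
\widehat\kappa(\theta)\widehat F_D(\theta)\,
\overline{\widehat\kappa(\tilde\theta)\widehat F_{\tilde D}(\tilde\theta)}
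\sum_{Y<p\le2Y}e\big(-k(\theta-\tilde\theta)p\big)\,d\beta.
\]
Here $\tilde m(\theta-\tilde\theta)=(\tilde m-m)\theta$. Putting
$q=|k(\tilde m-m)|\in[1,Q]$, we get
$\|k(\theta-\tilde\theta)\|_\T\ge\|q\theta\|_\T/Q$. Recall that $p$ runs over
all integers of the interval, so the sum over $p$ is
$\ll\min(Y,Q/\|q\theta\|_\T)$. By Lemma~\ref{lem:kernel} and Cauchy--Schwarz,
the inner sum in \eqref{eq:expand} is $\ll QY_1\|F_D\|_2\|F_{\tilde D}\|_2$.

Given $m$ and $\tilde m$, each of $D,\tilde D$ determines the other. Since
$|\Mc|\le Q$, the terms with $m\ne\tilde m$ contribute
$\ll Q^3Y_1\|F\|_2^2\le Y\|F\|_2^2$.
\end{proof}

\subsection{Random congruences}
The functions $f_i$ are supported on states with $a$ free. Such a state is
determined by the pair $(b,p)$, where $b=\Pi a$, and the set of possible $b$
is periodic modulo $W$. In these coordinates, the entry of $T$ in row $(b,p)$
and column $(b',p')$ is the sum of $\kappa(t)$ over the pairs $(D,t)$ such
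that $D$ fits both states and
\begin{equation}\label{eq:edge}
b-b'=D\big(k(p-p')+t\big),\qquad 0\le t\le Y_1.
\end{equation}
It is unchanged if the same multiple of $W$ is added to $b$ and $b'$, and it
vanishes unless $|b-b'|\le Y^2$.

Choose $E\in[Y^2,2Y^2)$ of the form $2^sW$. Let $T_0$ be the submatrix of $T$
with rows and columns
\[
(b,p):\ 0\le b<E,\ p\in\Pc_1,\qquad\qquad
(b',p'):\ -E\le b'<2E,\ p'\in\Pc_2.
\]
It has at most $Y^4$ rows and $Y^4$ columns, and its entries are bounded by
$\Delta$. For $\omega\in\prod_{p\in\Pc}\Z/p\Z$, let $T_\omega$ be obtained
from $T_0$ by keeping the rows with $b\equiv\omega_p\md p$ and the columns
with $b'\equiv\omega_{p'}\md{p'}$. In this subsection the $\omega_p$ are
independent and uniformly distributed.

\begin{lem}\label{lem:chernoff}
Let $B$ be a matrix with at most $Y^4$ columns, whose rows are partitioned
into blocks $B_{p,r}$, where $p\in\Pc_i$ and $r\in\Z/p\Z$. Suppose that
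$\|B_{p,r}\|^2\le\rho$ for all $p,r$. Let $B'$ consist of the blocks
$B_{p,\omega_p}$. Then, with probability at least $1-Y^42^{-L}$,
\[
\|B'\|^2\le6\|B\|^2/Y+L\rho.
\]
\end{lem}

\begin{proof}
The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} gives the following.
Let $X_p$ be independent positive semidefinite $d\times d$ matrices with
$\|X_p\|\le\rho$ and $\|\sum\mathbb EX_p\|\le\mu$. Then for $s\ge e\mu$,
\[
\mathbb P\Big(\Big\|\sum X_p\Big\|\ge s\Big)\le d\,(e\mu/s)^{s/\rho}.
\]
Take $X_p=B_{p,\omega_p}^*B_{p,\omega_p}$, so that $\sum X_p=B'^*B'$. We have
$\sum\mathbb EX_p=\sum_{p,r}p^{-1}B_{p,r}^*B_{p,r}\le B^*B/Y$. Now choose
$\mu=\|B\|^2/Y$ and $s=6\mu+L\rho$.
\end{proof}

\begin{lem}\label{lem:random}
There is a constant $C_1\ge1$ such that
$\|T_\omega\|\le\Lambda:=C_1L\Delta^{1/2}$ with probability at least
$1-Y^52^{-L}$.
\end{lem}

\begin{proof}
Split $T_0$ into the part with $t=0$ in \eqref{eq:edge}, where $\kappa(t)=1$,
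and the part with $t\ge1$, where $|\kappa(t)|\le Q^2/Y_1$. We apply Schur's
test to the two parts separately.

Fix a row $(b,p)$, a prime $p'\in\Pc_2$, and the class of $b'$ modulo $p'$.
By \eqref{eq:edge}, this fixes $D(kp+t)$ modulo $p'$. If $t=0$, then $D$ is
determined, because $p'\nmid kp$ and $D<p'$. If $t\ge1$, then each $D$
determines $t$, because $Y_1<p'$. Hence the absolute row sums of the two
parts, over the columns in one class modulo one prime $p'$, are at most
\begin{equation}\label{eq:oneclass}
1\qquad\text{and}\qquad\Delta Q^2/Y_1.
\end{equation}
The same holds with rows and columns interchanged.

\emph{Sampling the columns.} Given a column, each triple $(D,t,p)$ yields at
most one row. So the absolute column sums of the two parts are at most
$\Delta Y$ and $\Delta YQ^2$. By \eqref{eq:oneclass}, the block of columns in
one class modulo one prime has norm at most
\[
(\Delta Y)^{1/2}\big(1+(\Delta Q^4/Y_1)^{1/2}\big)\le2(\Delta Y)^{1/2}.
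\]
Let $T'$ consist of all rows of $T_0$ and the columns selected by $\omega$.
Apply Lemma~\ref{lem:chernoff} to $T_0^*$, and use Lemma~\ref{lem:full}.
Outside an event of probability at most $Y^42^{-L}$, we get
\begin{equation}\label{eq:Tprime}
\|T'\|^2\ll L\Delta Y.
\end{equation}
Also, $\sum_{p'\in\Pc_2}1/p'\le1$. So a given integer $h$ satisfies
$h\equiv\omega_{p'}\md{p'}$ for more than $L$ primes $p'\in\Pc_2$ with
probability at most $1/\lceil L\rceil!\le2^{-L}$. Outside an event of
probability at most $5E2^{-L}$, no integer $|h|\le2E$ has this property. Fix
$(\omega_{p'})_{p'\in\Pc_2}$ outside these two events.

\emph{Sampling the rows.} Fix a row $(b,p)$ and a pair $(D,t)$. If a column
$(b',p')$ of $T'$ satisfies \eqref{eq:edge}, then the integer $h=b-D(kp+t)$
has $|h|\le2E$ and $h\equiv\omega_{p'}\md{p'}$. So there are at most $L$ such
columns. The absolute row sums of the two parts of $T'$ are therefore at most
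$\Delta L$ and $\Delta LQ^2$. By \eqref{eq:oneclass}, with rows and columns
interchanged, the block of rows of $T'$ in one class modulo one prime has
norm at most $2(\Delta L)^{1/2}$.

The variables $(\omega_p)_{p\in\Pc_1}$ are independent of those already
fixed. By Lemma~\ref{lem:chernoff} and \eqref{eq:Tprime}, we have
$\|T_\omega\|^2\ll L^2\Delta$ outside a further event of probability at most
$Y^42^{-L}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:minor}}

\begin{proof}
On the support of $f_1$ we have $0<b<XE$. Split the rows in
\eqref{eq:padded} into the ranges $jE\le b<(j+1)E$, for integers $0\le j<X$.
The $j$-th range interacts only with columns satisfying
$(j-1)E\le b'<(j+2)E$. Translate $b$ and $b'$ by $-jE$. The conditions
$p\mid a$ and $p'\mid a'$ then select exactly the matrix $T_{\omega(j)}$,
where
\[
\omega(j)=(-jE\bmod p)_{p\in\Pc}.
\]

Let $R=\lfloor L^{1/2}\rfloor$ and
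$\Theta(\omega)=\operatorname{tr}(T_\omega T_\omega^*)^R$. When expanded,
$\Theta$ is a sum of at most $Y^{8R}$ terms. Each term is a product of $2R$
entries of $T_0$, times the indicator of $2R$ conditions of the form
$\omega_p\equiv b\md p$. The primes of $\Pc$ do not divide $E$. By the
Chinese remainder theorem, the proportion of $j$ for which $\omega(j)$
satisfies these conditions differs from their probability by at most $1/X$.

Now $Y^{8R}\Delta^{2R}=\exp(O(L^{7/10}))$. By Lemma~\ref{lem:random}, the
average of $\Theta(\omega(j))$ over $j$ is therefore at most
\[
Y^4\Lambda^{2R}+\big(Y^52^{-L}+X^{-1}\big)Y^{8R}\Delta^{2R}\le2Y^4\Lambda^{2R}.
\]
Since $\Theta(\omega)\ge\|T_\omega\|^{2R}$, the proportion of $j$ with
$\|T_{\omega(j)}\|>2\Lambda$ is at most $2Y^44^{-R}\le Y^{-10}$. Each such
$j$ contributes at most $Y^8\Delta$ to \eqref{eq:padded}, so together they
contribute $O(X)$.

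For the other $j$ we use the norm bound and Cauchy--Schwarz, noting that each
column is used for at most three values of $j$. This gives
\[
|\Dc||S|\ll\Lambda\|f_1\|_2\|f_2\|_2+X
\ll LJ^{K/2}\cdot\frac{|\Dc|XY}{J^K}.
\]
Hence $S\ll XYLJ^{-K/2}\ll XYL^{1-K/40}$.
\end{proof}

\end{document}
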